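\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,tcolorbox}
\usepackage[margin=2.3cm]{geometry}
\tcbset{arc=0mm,colframe=white,colback=black!10!white}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Assumptions}[Theorem]{Assumptions}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\renewcommand{\u}{\mathbf u}
\newcommand{\U}{\mathbf U}
\newcommand{\vv}{\mathbf v}
\newcommand{\J}{\mathbf J}
\newcommand{\jj}{\mathbf j}
\newcommand{\G}{\mathbf G}
\newcommand{\B}{\mathbf B}
\newcommand{\K}{\mathbf K}
\newcommand{\R}{\mathbf R}
\newcommand{\N}{\mathbf N}
\newcommand{\bz}{\boldsymbol\zeta}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\D}{\mathrm D}
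\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\DeclareMathOperator{\di}{div}

\title{Relative energy and uniqueness for degenerate phase separation models in the presence of pure phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Cahn-Hilliard equation with mobility $1-\phi^2$ and its extension to viscoelastic phase separation. We prove weak-strong uniqueness in every space dimension without assuming that either solution avoids the pure phases. In particular, the strong solution may have a moving free boundary. For the Cahn-Hilliard equation we also construct such strong solutions. As a result, the weak solution is unique on an initial time interval for every smooth datum with values in $[-1,1]$ if the potential is logarithmic, and for every datum with a smooth non-degenerate free boundary if the potential is regular. For symmetric data near a stable equilibrium of the latter type, uniqueness holds for all times. The method also gives a rate for the deep quench limit, and weak-strong uniqueness for the thin-film equation with linear mobility and a moving contact line.
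\end{abstract}

\section{Introduction}

Two components cannot interdiffuse where one of them is absent. Realistic models of demixing therefore use a mobility that vanishes in the pure phases. This applies to the Cahn-Hilliard equation, and equally to the models of viscoelastic phase separation due to Tanaka \cite{T} and Zhou, Zhang and E \cite{ZZE}.

Elliott and Garcke \cite{EG} constructed global weak solutions of the degenerate Cahn-Hilliard equation in 1996 and left their uniqueness open. Existence was later extended to two-phase flows \cite{ADG} and to viscoelastic phase separation \cite{BL2,B}. The notion of solution is very weak, since the chemical potential is not determined in the pure phases; see \cite{CGGGR} for a recent discussion. The uniqueness theorems in \cite{BB,CGGG} need a positive mobility. So does the weak-strong uniqueness principle of Brunk and Luk\'a\v cov\'a-Medvi\v dov\'a \cite{BL}, which is our starting point. Its counterpart for degenerate mobilities in \cite{B} is conditional.

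A similar gap exists for the thin-film equation $\p_th+\di(h\na\Delta h)=0$, which describes the behaviour near a pure phase. On the one hand, there are global weak solutions with zero contact angle \cite{BBD,DGG}. Without a condition on the angle they are not unique \cite{BBD}. On the other hand, there are classical solutions of the free boundary problem \cite{GKO,GK,J,S}, and these are unique within classes that prescribe the behaviour at the free boundary. Uniqueness for a Dirac mass in one dimension is shown in \cite{MMT}. To our knowledge it has not been known, for either equation, whether a weak solution has to follow a general classical solution with a moving free boundary. It could, for instance, leave droplets or a film behind a receding front.

We prove that this does not happen. Our relative energy is a Bregman distance for the gradient energy \emph{under the constraint} $|\phi|\le1$. It contains a Lagrange multiplier supported in the pure phases of the strong solution, and so it is linear in the mass that the weak solution puts there. The multiplier jumps at the free boundary, but the resulting singular terms cancel because the free boundary moves with the material. The remaining cubic terms are controlled by a weighted second-order estimate for the difference of the two solutions. The argument allows for the flow and the bulk stress, with or without stress diffusion.

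To obtain uniqueness theorems whose hypotheses concern only the initial data, we then construct strong solutions of the Cahn-Hilliard equation that start from data with pure phases. For a regular potential we solve a fourth-order free boundary problem in arbitrary dimension and geometry. For a logarithmic potential we treat all smooth data, with no condition on the set $\{|\phi_0|=1\}$. We do not settle uniqueness for arbitrary data of finite energy or beyond singularities.

Several tools come from earlier work. The decomposition of the relative energy and the treatment of the flow follow \cite{BL}. The capillary commutator is handled as for Korteweg fluids \cite{GLT}. Lemma~\ref{lem:H} is a relative version of an entropy identity in \cite{DGG}. The linearization at the free boundary is essentially the square of a second-order operator, as is known for thin films \cite{GKO,J,S}, and our function spaces are of the type introduced in \cite{BG}. Overcoming a Gronwall factor $1/t$ by subtracting a Taylor polynomial is a device from the theory of weakly hyperbolic equations \cite{O}.

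\section{Mathematical Model}

Let $\Omega$ be a flat rectangular torus of dimension $d\ge1$. We rescale the volume fraction so that the pure phases are $\phi=\pm1$, and we normalize the interface parameter to one. With the bulk stress $q$ and the velocity $\u$, the total energy is
\[
E_{tot}=E_{mix}(\phi)+\int_\Omega\tfrac12q^2+\tfrac12|\u|^2,\qquad E_{mix}(\phi)=\int_\Omega\tfrac12|\na\phi|^2+F(\phi).
\]
We consider the reduced viscoelastic phase separation model of \cite{BL,B}:
\begin{tcolorbox}
\vspace{-1em}
\begin{align}\label{eq:model}
\begin{split}
\p_t\phi+\u\cdot\na\phi&=\di(n(\phi)\J),\qquad \J=n(\phi)\na\mu-\na(A(\phi)q),\qquad \mu=-\Delta\phi+F'(\phi),\\
\p_tq+\u\cdot\na q&=-q/\tau(\phi)-A(\phi)\di\J+\varepsilon_1\Delta q,\\
\p_t\u+(\u\cdot\na)\u&=\di(\eta(\phi)\D\u)-\na p-\di(\na\phi\otimes\na\phi),\qquad\di\u=0.
\end{split}
\end{align}
\end{tcolorbox}
\noindent Here $\D\u$ is the symmetric gradient. If we set $A=0$, $q=0$, $\u=0$ and drop the momentum equation, we obtain the Cahn-Hilliard equation with mobility $m=n^2$,
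\begin{equation}\label{eq:CH}
\p_t\phi=\di\big(m(\phi)\na(-\Delta\phi+F'(\phi))\big).
\end{equation}
All definitions, statements and proofs for \eqref{eq:model} include this case.

\begin{Assumptions}\label{ass}
The following is assumed throughout.
\begin{itemize}
\item $m(s)=1-s^2$ and $n=\sqrt m$.
\item $F\in C([-1,1])$ and $F''=f+\theta/m$ on $(-1,1)$, with $f,\theta\in C^\infty([-1,1])$. Either
\[
\text{(L)}\quad\theta>0\text{ on }[-1,1],\qquad\text{or}\qquad\text{(R)}\quad\theta\equiv0.
\]
\item $A=n^3A_0$. The functions $A_0\ge0$, $\tau>0$, $\eta>0$ are smooth on $[-1,1]$, and $\varepsilon_1\ge0$.
\end{itemize}
\end{Assumptions}

The logarithmic case (L) contains all Flory-Huggins potentials
\[
F(s)=\theta_+(1+s)\ln(1+s)+\theta_-(1-s)\ln(1-s)+\chi(1-s^2),\qquad\theta_\pm>0.
\]
The regular case (R) contains the Ginzburg-Landau potential $(1-s^2)^2$ and the deep quench potential $(1-s^2)/2$. The form of $A$ ensures that $A/n$ and $A'/n$ are bounded, as in \cite{BL2}.

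\section{Preliminaries}

We write $\Omega_T=\Omega\times[0,T]$ and $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. Integrals without a domain are taken over $\Omega$. Quotients by $m(\phi)$ or $n(\phi)$ are set to zero where $|\phi|=1$. Note that $\na\phi=0$ a.e. on that set. The coupling to the bulk stress is expressed by
\[
S(\phi,\jj)=A_0(\phi)\big(m(\phi)\di\jj+\phi\na\phi\cdot\jj\big),\qquad
\K(\phi,Q)=\na\big(m(\phi)A_0(\phi)Q\big)-\phi A_0(\phi)Q\na\phi.
\]
Where $|\phi|<1$ we have $S(\phi,\jj)=A(\phi)\di(\jj/n(\phi))$. Moreover,
\begin{equation}\label{eq:SK}
\na(A(\phi)Q)=n(\phi)\K(\phi,Q),\qquad\int\K(\phi,Q)\cdot\jj=-\int Q\,S(\phi,\jj).
\end{equation}

\begin{Definition}\label{def:weak}
Let $\phi_0\in H^1(\Omega)$ and $q_0,\u_0\in L^2(\Omega)$, with $|\phi_0|\le1$ and $\di\u_0=0$. A \emph{weak solution} of \eqref{eq:model} consists of
\begin{gather*}
\phi\in C_w([0,T];H^1)\cap L^2(0,T;H^2),\quad|\phi|\le1,\qquad\J\in L^2(\Omega_T),\\
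q,\u\in C_w([0,T];L^2),\qquad\varepsilon_1q,\ \u\in L^2(0,T;H^1),\qquad\di\u=0,
\end{gather*}
which attain the initial data and have the following properties.
\begin{itemize}
\item The three evolution equations hold in distributions. Here $A\di\J$ means $\di(A\J)-A'\na\phi\cdot\J$, and the momentum equation is tested with solenoidal fields.
\item For a.e. $t$ and all smooth vector fields $\bz$,
\begin{equation}\label{eq:flux}
\int n(\phi)\J\cdot\bz=\int\Delta\phi\di(m(\phi)\bz)+(mF'')(\phi)\na\phi\cdot\bz+q\,S(\phi,m(\phi)\bz).
\end{equation}
\item For a.e. $t$,
\begin{equation}\label{eq:energy}
E_{tot}(t)+\int_0^t\!\!\int|\J|^2+\frac{q^2}{\tau(\phi)}+\varepsilon_1|\na q|^2+\eta(\phi)|\D\u|^2\le E_{tot}(0).
\end{equation}
\end{itemize}
\end{Definition}

For \eqref{eq:CH} this is the notion of \cite{EG} together with the energy inequality. Since $n,A,A'$ vanish at $\pm1$, we may and do take $\J=0$ on $\{|\phi|=1\}$. By approximation, Lipschitz test functions are allowed in the evolution equations. Also $\p_t\phi\in L^2(0,T;H^{-1})$. The next result is proved in the Appendix by the regularization of \cite{EG}.

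\begin{Theorem}\label{thm:ex}
For $d\le3$ a weak solution exists for all such data and all $T>0$.
\end{Theorem}

\begin{Lemma}\label{lem:basic}
For every weak solution the following holds.
\begin{enumerate}
\item[(i)] $\na\phi/n(\phi)\in L^4(\Omega_T)$. In particular $\J_0:=\J-n(\phi)F''(\phi)\na\phi\in L^2(\Omega_T)$.
\item[(ii)] For a.e. $t$ and every $\jj\in H^1(\Omega)^d$ with $|\jj|\le C(m(\phi)+|\na\phi|)$ for some $C$,
\begin{equation}\label{eq:flux0}
\int\J_0\cdot\frac{\jj}{n(\phi)}=\int\Delta\phi\di\jj+q\,S(\phi,\jj).
\end{equation}
\item[(iii)] Inequality \eqref{eq:energy} remains true if $E_{tot}$ is replaced by $E_0=\frac12(\|\na\phi\|_2^2+\|q\|_2^2+\|\u\|_2^2)$ and $|\J|^2$ by $\J\cdot\J_0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) This is the square root estimate of \cite{LV}. A bounded $H^2$ function belongs to $W^{1,4}$. For $h=1\pm\phi+\kappa$ with $\kappa>0$ we have
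\[
\int\frac{|\na h|^4}{h^2}=\int\frac{\di(|\na h|^2\na h)}{h}\le C\|\na^2\phi\|_2\Big(\int\frac{|\na h|^4}{h^2}\Big)^{1/2}.
\]
Let $\kappa\to0$ and integrate in time.

(ii) By density, \eqref{eq:flux} holds for $\bz\in H^1\cap L^4$. Choose $\chi_\kappa\in C_c^\infty(-1,1)$ with $0\le\chi_\kappa\le1$, $|\chi_\kappa'|\le C/m$ and $\chi_\kappa=1$ on $[-1+\kappa,1-\kappa]$. Taking $\bz=\chi_\kappa(\phi)\jj/m(\phi)$ gives \eqref{eq:flux0} for $\chi_\kappa(\phi)\jj$. By (i), both $\jj/n(\phi)$ and $\na\phi\cdot\jj/m(\phi)$ lie in $L^2$. Moreover $\jj$, and hence $\na\jj$, vanishes a.e. on $\{|\phi|=1\}$. Dominated convergence gives the claim as $\kappa\to0$.

(iii) Apply the chain rule to $\int F(\kappa\phi)$ and let $\kappa\uparrow1$. Since $|F''(\kappa\phi)|\le C/m(\phi)$, part (i) gives
\[
\int F(\phi(t))-\int F(\phi_0)=-\int_0^t\!\!\int\J\cdot(\J-\J_0).
\]
Subtract this from \eqref{eq:energy}.
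\end{proof}

For $w\in H^2\cap W^{1,4}$ and $\mathbf Y\in W^{1,4}\cap L^\infty$, integration by parts gives
\begin{equation}\label{eq:kort}
\int\mathbf Y\cdot\na^2w\na w=-\frac12\int|\na w|^2\di\mathbf Y,\qquad
\int(\mathbf Y\cdot\na w)\Delta w=\int\frac12|\na w|^2\di\mathbf Y-\na w\cdot\na\mathbf Y\na w.
\end{equation}

We now define strong solutions. Let $D\subset\Omega$ be a smooth open set, possibly $D=\Omega$. In case (L) we require $D=\Omega$. Let $\M(t)$ be the image of $D$ under a family of diffeomorphisms of $\Omega$ of class $C^6$ in $(x,t)$. Put $\Gamma(t)=\p\M(t)$ and $\PP(t)=\Omega\setminus\overline{\M(t)}$. The corresponding space-time sets are $\M,\Gamma,\PP$.

\begin{Definition}\label{def:strong}
A triple $(\psi,Q,\U)$ of Lipschitz functions on $\Omega_T$ with $|\psi|\le1$ and $\di\U=0$ is a \emph{strong solution} if the following holds for some $\M$ as above.
\begin{itemize}
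\item $\psi,Q\in C^5(\overline\M)$, and $|\psi|=1$ on $\PP$.
\item On $\Gamma$, the traces from $\M$ satisfy $\na\psi=0$ and $\psi\Delta\psi<0$.
\item Put $\jj_*=0$ on $\PP$, and on $\overline\M$ put
\[
\G=-\na\Delta\psi+f(\psi)\na\psi-\K(\psi,Q),\qquad\jj_*=m(\psi)\G+\theta(\psi)\na\psi.
\]
Then the momentum equation holds for $(\psi,\U)$ in distributions, and so do
\begin{equation}\label{eq:strong}
\p_t\psi+\U\cdot\na\psi=\di\jj_*,\qquad\p_tQ+\U\cdot\na Q=-Q/\tau(\psi)-S(\psi,\jj_*)+\varepsilon_1\Delta Q.
\end{equation}
\end{itemize}
\end{Definition}

The values $\psi=\pm1$ are also allowed inside $\M$. We have $\psi\in W^{2,\infty}(\Omega_T)$, but $\Delta\psi$ jumps across $\Gamma$. A strong solution is a weak solution with $\J=\jj_*/n(\psi)$ and with equality in \eqref{eq:energy}. Indeed, $m(\psi)$ and $\jj_*$ vanish on $\Gamma$, so integration by parts produces no boundary terms, and the potential is treated as in Lemma~\ref{lem:basic}(iii).

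\section{Relative energy}

The first step is to continue $-\Delta\psi$ into the pure phases with the correct sign.

\begin{Lemma}\label{lem:ext}
Let $(\psi,Q,\U)$ be a strong solution. Extend $\G$ to a field in $C^2(\Omega_T)$ and put $\B=\U+2\psi\G$. There are $\pi\in C^1(\Omega_T)$ and $c>0$ such that $\pi=-\Delta\psi$ on $\M$ and $\psi\pi\ge c$ on $\PP$. The function $\lambda=\pi\mathbf 1_\PP$ satisfies, in distributions,
\begin{equation}\label{eq:lambda}
\pi=-\Delta\psi+\lambda,\qquad\p_t\lambda+\di(\lambda\B)=\omega,\qquad\text{where }|\omega|\le C|\lambda|.
\end{equation}
\end{Lemma}

\begin{proof}
Any $C^1$ extension $\tilde\pi$ of $-\Delta\psi|_{\overline\M}$ satisfies $\psi\tilde\pi>0$ near $\Gamma$. On $\PP$ we take $\pi=\zeta\tilde\pi+(1-\zeta)\psi$, where $\zeta$ is a cut-off supported in this neighbourhood and equal to one near $\Gamma$.

If $\Gamma\ne\emptyset$, then $\theta=0$, and the equation for $\psi$ reads
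\[
(\p_t+\B\cdot\na)\psi=m(\psi)\di\G.
\]
Let $\mathsf d$ be the signed distance to $\Gamma(t)$. In $\M$ near $\Gamma$ we have $1-|\psi|=a\,\mathsf d^2$ with a positive $C^1$ function $a$. Dividing the equation by $\mathsf d$ and letting $\mathsf d\to0$ gives $(\p_t+\B\cdot\na)\mathsf d=0$ on $\Gamma$. Thus $\Gamma$ is transported by $\B$, and \eqref{eq:lambda} holds with $\omega=(\p_t\pi+\di(\pi\B))\mathbf 1_\PP$.
\end{proof}

Given a weak and a strong solution, we write $w=\phi-\psi$, $r=q-Q$, $\vv=\u-\U$ and define
\begin{equation}\label{eq:E}
\E=\int\tfrac12|\na w|^2+\tfrac12w^2-\lambda w+\tfrac12r^2+\tfrac12|\vv|^2.
\end{equation}
On $\PP$ we have $\psi w\le0$ and $m(\phi)\le2|w|$. Hence $-\lambda w=|\lambda||w|$, and
\begin{equation}\label{eq:coerc}
\|w\|_{H^1}^2+\|r\|_2^2+\|\vv\|_2^2+\int_{\PP(t)}\big(|w|+m(\phi)\big)\le C\E.
\end{equation}
The relative flux and the relative dissipation are
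\[
\R=\J_0-n(\phi)\big(\na(\pi-w)-\K(\phi,Q)\big),\qquad
\mathcal D=\int|\R|^2+\frac{r^2}{\tau(\phi)}+\varepsilon_1|\na r|^2+\eta(\phi)|\D\vv|^2.
\]

\begin{tcolorbox}
\begin{Theorem}[Relative energy and weak-strong uniqueness]\label{thm:rel}
Let $d\ge1$ and let $(\psi,Q,\U)$ be a strong solution of \eqref{eq:model} on $[0,T]$. There is a constant $C$, depending only on this solution and the model, such that every weak solution satisfies
\begin{equation}\label{eq:rel}
\E(t)+\frac12\int_0^t\mathcal D\le\E(0)+C\int_0^t\E\qquad\text{for a.e. }t\in(0,T).
\end{equation}
In particular $\E(t)\le e^{Ct}\E(0)$. A weak solution with the same initial data as $(\psi,Q,\U)$ coincides with it on $\Omega_T$.
\end{Theorem}
\end{tcolorbox}

We call $\phi_0\in C^1(\Omega;[-1,1])$ a \emph{free boundary datum} if
\begin{itemize}
\item $D=\{|\phi_0|<1\}$ is a smooth open set with $\p D\ne\emptyset$;
\item $\phi_0\in C^\infty(\overline D)$, and the trace of $\Delta\phi_0$ from $D$ vanishes nowhere on $\p D$.
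\end{itemize}
No smallness or compatibility condition is imposed.

\begin{tcolorbox}
\begin{Theorem}[Uniqueness for data with pure phases]\label{thm:wp}
Let $d\ge1$ and assume one of the following.
\begin{enumerate}
\item[(i)] The potential is logarithmic and $\phi_0\in C^\infty(\Omega;[-1,1])$.
\item[(ii)] The potential is regular and $\phi_0$ is a free boundary datum.
\end{enumerate}
Then there is $T>0$ such that \eqref{eq:CH} has exactly one weak solution on $[0,T]$ with datum $\phi_0$, and this solution is strong. In case (i), $|\phi|<1$ on $\Omega\times(0,T]$ unless $\phi_0\equiv\pm1$. In case (ii), the set $\{|\phi(t)|<1\}$ is diffeomorphic to $D$ for every $t\le T$.
\end{Theorem}
\end{tcolorbox}

By Theorem~\ref{thm:rel}, uniqueness persists as long as the solution stays strong. Theorem~\ref{thm:global} below gives data with a moving free boundary for which it persists forever. The next two results are by-products of the proofs. The first adds a rate to the convergence along subsequences proved in \cite{EG}.

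\begin{Corollary}[Deep quench limit]\label{cor:quench}
Let $(\psi,Q,\U)$ be a strong solution for $F''=f$. Every weak solution for $F''=f+\theta/m$, with a constant $\theta\in(0,1]$, satisfies $\E(t)\le C(\E(0)+\theta)$ for a.e. $t\le T$. The constant does not depend on $\theta$.
\end{Corollary}

\begin{Corollary}[Thin films]\label{cor:film}
Weak-strong uniqueness and Theorem~\ref{thm:wp}(ii) also hold for $\p_t\phi+\di(\phi\na\Delta\phi)=0$. Here the definitions are read with $m(s)=s$, $F=0$, the constraint $\phi\ge0$ and the pure phase $\phi=0$. The condition on $\Gamma$ is $\na\psi=0$, $\Delta\psi>0$.
\end{Corollary}

\section{Relative Energy Proof}

In this section $m,n,m'$ without an argument are evaluated at $\phi$. Differential inequalities are understood after integration over $(0,t)$ for a.e. $t$. Constants never depend on the weak solution.

\subsection{Decomposition of the relative energy}

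By \eqref{eq:lambda},
\[
\E=E_0+\underbrace{\int\tfrac12w^2-\pi w-\tfrac12|\na\psi|^2}_{=:I_\phi}+\underbrace{\int\tfrac12Q^2-qQ}_{=:I_q}+\underbrace{\int\tfrac12|\U|^2-\u\cdot\U}_{=:I_\u}.
\]
The term $E_0$ is controlled by Lemma~\ref{lem:basic}(iii). We introduce the relative chemical potential
\[
\sigma=-\Delta w+w-\lambda=-\Delta\phi-(\pi-w).
\]
For every $\jj$ as in Lemma~\ref{lem:basic}(ii), identities \eqref{eq:flux0} and \eqref{eq:SK} give
\begin{equation}\label{eq:R}
\int\R\cdot\frac{\jj}{n}=\int-\sigma\di\jj+r\,S(\phi,\jj).
\end{equation}

\subsection{Cahn-Hilliard equation}

Since $\lambda\p_t\psi=0$, we have $\ddt\frac12\|\na\psi\|_2^2=\int\pi\p_t\psi$. Therefore
\[
\ddt I_\phi=-\langle\p_t\phi,\pi-w\rangle-\int w(\p_t\pi+\p_t\psi).
\]
By \eqref{eq:lambda}, $\p_t\pi=-\Delta\p_t\psi-\di(\lambda\B)+\omega$. The functions $\p_t\pi$, $\p_t\psi$, $\lambda\B$ and $\omega$ are bounded, so this identity can be tested with $w\in L^2(0,T;H^2)$. Using also the equation for $\phi$, we obtain
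\begin{equation}\label{eq:Iphi}
\ddt I_\phi=\int n\J\cdot\na(\pi-w)+(\pi-w)\u\cdot\na\phi-\sigma\p_t\psi-\lambda\B\cdot\na w-\omega w.
\end{equation}
The last term contributes at most $C\E$. The term $\lambda\B\cdot\na w$ is not controlled by $\E$. It will cancel in Section~\ref{sec:rem}.

\subsection{Bulk stress and Navier-Stokes equations}

We test the equation for $q$ with $Q$ and the equation for $Q$ with $r$. After subtracting the corresponding dissipation of $E_0$, this gives
\begin{align}
\ddt I_q-\int\Big(\frac{q^2}{\tau(\phi)}+\varepsilon_1|\na q|^2\Big)
={}&-\int\Big(\frac{r^2}{\tau(\phi)}+\varepsilon_1|\na r|^2\Big)+\int rS(\psi,\jj_*)-n\J\cdot\K(\phi,Q)\notag\\
&+\int rQ\Big(\frac1{\tau(\psi)}-\frac1{\tau(\phi)}\Big)-r\,\vv\cdot\na Q.\label{eq:Iq}
\end{align}
The last integral is at most $C\E$. In the same way we test the two momentum equations with $\U$ and $\vv$. Since $-\Delta\psi\na\psi=\pi\na\psi$, we find
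\begin{align}
\ddt I_\u-\int\eta(\phi)|\D\u|^2={}&\int-\eta(\phi)|\D\vv|^2+(\eta(\psi)-\eta(\phi))\D\U:\D\vv-(\vv\cdot\na)\U\cdot\vv\notag\\
&+\int\Delta\phi\,\U\cdot\na\phi-\pi\,\vv\cdot\na\psi.\label{eq:Iu}
\end{align}
The first integral on the right is at most $-\frac12\int\eta(\phi)|\D\vv|^2+C\E$. The second one combines with the convective term in \eqref{eq:Iphi}. Because $\int w\,\vv\cdot\na w=0$, their sum is
\[
\int\pi\,\vv\cdot\na w-w\,\vv\cdot\na\psi-\sigma\,\U\cdot\na\phi\le C\E-\int\sigma\,\U\cdot\na\phi.
\]
We add \eqref{eq:Iphi}--\eqref{eq:Iu} to the inequality for $E_0$ and use $\p_t\psi+\U\cdot\na\phi=\di\jj_*+\U\cdot\na w$. The result is
\begin{equation}\label{eq:sum}
\ddt\E+\frac12\big(\mathcal D-\|\R\|_2^2\big)\le C\E+\int-\J\cdot\R-\sigma(\di\jj_*+\U\cdot\na w)+rS(\psi,\jj_*)-\lambda\B\cdot\na w.
\end{equation}

\subsection{A weighted second-order estimate}

\begin{Lemma}\label{lem:H}
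For a.e. $t$,
\[
\HH:=\int m|\na^2w|^2+|\na w|^4\le C\E+C\sqrt\E\,\|\R\|_2.
\]
\end{Lemma}

\begin{proof}
Let $I=\int\Delta w\di(m\na w)$. Taking $\jj=m\na w$ in \eqref{eq:R} gives
\[
I=\int n\R\cdot\na w-m|\na w|^2-\lambda\di(m\na w)-rS(\phi,m\na w).
\]
On $\PP$ we have $\na\psi=0$, so $\di(m\na w)=m\Delta w+m'|\na w|^2$ there. Everywhere,
\[
|S(\phi,m\na w)|\le C(m|\na^2w|+|\na w|+|\na w|^2).
\]
The bound for $\int_\PP m$ in \eqref{eq:coerc} therefore yields
\begin{equation}\label{eq:Iup}
I\le C\sqrt\E\big(\|\R\|_2+\sqrt\E+\sqrt\HH\big).
\end{equation}

For the lower bound put
\[
a_1=\int m|\na^2w|^2,\quad a_2=\int m|\Delta w|^2,\quad a_3=\int m'|\na w|^2\Delta w,\quad a_4=\int m'\,\na w\cdot\na^2w\na w.
\]
We write $\simeq$ for equality up to an error bounded by $C\int(|\na w|^2+|\na w|^3)$, and hence by $C(\E+\sqrt{\E\HH})$. We have $\na m=m'\na w+\mathbf Y$, where $\mathbf Y=m'\na\psi$ satisfies $|\na\mathbf Y|\le C(1+|\na w|)$. By \eqref{eq:kort}, the terms below that contain $\mathbf Y$ are errors of this kind. Thus $I\simeq a_2+a_3$, and
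\begin{align*}
a_2-a_1&=-\int\na m\cdot(\Delta w\na w-\na^2w\na w)\simeq a_4-a_3,\\
0&=\int\di(m'|\na w|^2\na w)\simeq a_3+2a_4-2\|\na w\|_4^4.
\end{align*}
Both identities are justified by mollifying $w$, and the second uses $m''=-2$. Eliminating $a_3$ and $a_4$, we get
\[
I\simeq\tfrac13a_2+\tfrac23a_1+\tfrac23\|\na w\|_4^4\ge\tfrac23\HH.
\]
Together with \eqref{eq:Iup} and Young's inequality, this proves the lemma.
\end{proof}

\subsection{Cross-diffusion remainder term}\label{sec:rem}

We compare $n\J$ with the flux $\jj=m(\phi)\G+\theta(\phi)\na\phi$, which is admissible in \eqref{eq:R}. By the definitions,
\[
\J-\R-\frac{\jj}{n}=n\big[\na\pi+f(\phi)\na\phi-\K(\phi,Q)-\G-\na w\big].
\]
The bracket is bounded by $C(|w|+|\na w|)$ on $\M$ and by $C(1+|\na w|)$ on $\PP$. By \eqref{eq:coerc}, $\|\J-\R-\jj/n\|_2^2\le C\E$. Hence \eqref{eq:R} gives
\[
-\int\J\cdot\R\le-\frac34\|\R\|_2^2+C\E+\int\sigma\di\jj-rS(\phi,\jj).
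\]
Since $m(\phi)-m(\psi)=-2\psi w-w^2$, we have
\[
\di(\jj-\jj_*)-\U\cdot\na w=-\di(w\B+w^2\G)+\Theta,\qquad\Theta:=\di\big(\theta(\phi)\na\phi-\theta(\psi)\na\psi\big).
\]
Thus \eqref{eq:sum} becomes
\begin{equation}\label{eq:rem}
\ddt\E+\frac12\mathcal D+\frac14\|\R\|_2^2\le C\E+P_1+P_2+P_3+P_4,
\end{equation}
where
\begin{align*}
P_1&=\int\lambda\big(\di(w\B+w^2\G)-\B\cdot\na w\big),&P_2&=\int(\Delta w-w)\di(w\B+w^2\G),\\
P_3&=\int\sigma\Theta,&P_4&=-\int r\big(S(\phi,\jj)-S(\psi,\jj_*)\big).
\end{align*}

In $P_1$ the uncontrolled term cancels, and \eqref{eq:coerc} gives
\[
P_1=\int\lambda w\di\B+\lambda\di(w^2\G)\le C\E.
\]
For $P_2$ we write
\[
\di(w\B+w^2\G)=(\B+2w\G)\cdot\na w+\big(w\di\B+w^2\di\G\big).
\]
The product of $\Delta w$ with the first term is handled by \eqref{eq:kort}. In its product with the second term we integrate by parts once, noting that $\di\G$ and $\di\B=2\di(\psi\G)$ are Lipschitz. This gives
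\[
P_2\le C\int w^2+|\na w|^2+|\na w|^3\le C(\E+\HH).
\]

In case (R) we have $P_3=0$. In case (L) we have $\lambda=0$, $\min\theta>0$ and
\[
|\Theta-\theta(\phi)\Delta w|\le C(|w|+|\na w|+|\na w|^2).
\]
Young's inequality then gives $P_3\le-\frac12\int\theta(\phi)|\Delta w|^2+C(\E+\HH)$. Finally, in both cases
\[
|S(\phi,\jj)-S(\psi,\jj_*)|\le C\big(m|\Delta w|+|w|+|\na w|+|\na w|^2\big),
\]
so $P_4\le C(\E+\HH)$.

\subsection{Gronwall-type estimates}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
The right-hand side of \eqref{eq:rem} is at most $C(\E+\HH)$. By Lemma~\ref{lem:H} it is at most $\frac14\|\R\|_2^2+C\E$. This proves \eqref{eq:rel}. The other claims follow from the Gronwall lemma and \eqref{eq:coerc}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quench}]
The only change is that now $\jj_*=m(\psi)\G$, so that $\Theta=\theta\Delta\phi$. Since $w$, $\lambda$ and $\Delta\psi$ are bounded,
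\[
P_3=\theta\int(-\Delta w+w-\lambda)(\Delta w+\Delta\psi)\le C\theta.
\]
The pointwise bound for $S(\phi,\jj)-S(\psi,\jj_*)$ acquires an additional term $C\theta$. So \eqref{eq:rel} holds with $C\theta t$ added on the right.
\end{proof}

\section{Construction of strong solutions}

By Theorem~\ref{thm:rel}, Theorem~\ref{thm:wp} follows once we have a strong solution with the stated properties.

\subsection{Logarithmic potentials}

Let $\theta_0=\min\theta>0$. Extend $g=\theta+mf$ smoothly to $\mathbb R$ and write \eqref{eq:CH} as
\begin{equation}\label{eq:log}
\p_t\psi=\mathcal F(\psi):=\di\big(-m(\psi)\na\Delta\psi+g(\psi)\na\psi\big).
\end{equation}
Fix an integer $N>d/2+24$.

\emph{Step 1. Approximation.} For $\kappa\in(0,1)$ the equation is uniformly parabolic near the datum $(1-\kappa)\phi_0$. It has a smooth local solution $\psi$ with this datum, which continues as long as $\|\psi\|_{H^N}$ stays bounded and $\max|\psi|$ stays away from $1$. The first condition implies the second, because $\p_th\ge-Ch$ at a spatial minimum of $h=1\pm\psi$. It therefore suffices to bound $\|\psi\|_{H^N}$ on a time interval independent of $\kappa$.

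Let $\Psi$ be the Taylor polynomial of $\psi$ at $t=0$ of degree $\ell$ in $t$, with $\ell$ to be chosen. Its coefficients are differential expressions in $(1-\kappa)\phi_0$, so they are bounded in every Sobolev space uniformly in $\kappa$. Hence there are $T_\ell\le1$ and $C_\ell$ such that
\[
\|\mathcal F(\Psi)-\p_t\Psi\|_{H^N}\le C_\ell t^\ell,\qquad\|\Psi\|_{H^{N+3}}\le\|\phi_0\|_{H^{N+3}}+1\qquad\text{for }t\le T_\ell.
\]
Put $z=\psi-\Psi$ and $Y=\|z\|_2^2+\|\na^Nz\|_2^2$. We work on the largest initial subinterval of $[0,T_\ell]$ on which $Y\le1$. There $\psi$ is bounded in $H^N$, and the constants $C$ below depend neither on $\kappa$ nor on $\ell$. In this subsection $m$ stands for the function $m(\psi(x,t))>0$.

\emph{Step 2. A pointwise bound.} We claim that
\begin{equation}\label{eq:beta}
\beta:=m+|\na^2m|+\frac{|\na m|^2}{m}\le C\min\Big\{1,\ \sqrt{m/t}+\sqrt t\Big\}.
\end{equation}
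Since $m\ge0$, Taylor's formula gives, for every unit vector $e$ and every $y>0$,
\[
y|\p_em|\le m+\tfrac12y^2\p_e^2m+Cy^3.
\]
The choice $y=m^{1/3}$ yields $\p_e^2m\ge-Cm^{1/3}$. The choice $y^2=m/(|\na^2m|+m^{1/3})$ yields $|\na m|^2/m\le C(|\na^2m|+m^{1/3})$. Hence
\[
\beta\le C\big((\Delta m)_++m^{1/3}\big)\le C.
\]
In particular $|\na\psi|\le C\sqrt m$, and \eqref{eq:log} implies $|\p_tm-\theta(\psi)\Delta m|\le C\sqrt m$. The equation also shows that $\p_t^2m$ is bounded, so
\[
0\le m(x,0)\le m(x,t)-t\,\p_tm(x,t)+Ct^2.
\]
Thus $\theta_0(\Delta m)_+\le m/t+Ct+C\sqrt m$. Since $m^{1/3}\le m/t+\sqrt t$, we get $\beta\le C(m/t+\sqrt t)$. Together with $\beta\le C$ this is \eqref{eq:beta}.

\emph{Step 3. Energy estimate.} The difference $z$ satisfies
\[
\p_tz=\di\big(-m\na\Delta z+g(\psi)\na z+\mathbf c\big)+\mathcal F(\Psi)-\p_t\Psi,
\]
where $\mathbf c=-(m(\psi)-m(\Psi))\na\Delta\Psi+(g(\psi)-g(\Psi))\na\Psi$ obeys $\|\mathbf c\|_{H^N}\le C\sqrt Y$. Put
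\[
Y_1=\|\na^{N+1}z\|_2^2,\qquad Y_2=\int m|\na^{N+2}z|^2.
\]
We apply $\na^N$ and test with $\na^Nz$. The leading term is
\[
\int m\,\na\Delta\na^Nz\cdot\na\na^Nz=-Y_2+\frac12\int\Delta m\,|\na^{N+1}z|^2.
\]
The terms with one or two derivatives on $m$ are bounded by $\frac12Y_2+C\int\beta|\na^{N+1}z|^2$. Those with three or more are bounded by $C\sqrt{YY_1}$, by the Moser product estimate for $\na^3m,\na^3z\in H^{N-3}$. The same bound holds for the terms containing $\mathbf c$ or derivatives of $g(\psi)$. Since $g(\psi)\ge\theta_0-Cm$, we arrive at
\[
\frac12Y'+\theta_0Y_1+\frac12Y_2\le C\int\beta|\na^{N+1}z|^2+C\sqrt{YY_1}+CY+C_\ell t^\ell\sqrt Y.
\]
As $\na\sqrt m$ is bounded, an integration by parts gives $\int\sqrt m\,|\na^{N+1}z|^2\le C\sqrt{Y(Y_1+Y_2)}$. By \eqref{eq:beta},
\[
\int\beta|\na^{N+1}z|^2\le C\sqrt t\,Y_1+C\sqrt{Y/t}\,\sqrt{Y_1+Y_2}.
\]
For small $t$ we can absorb $Y_1$ and $Y_2$, and we obtain
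\[
Y'\le\frac{C_*}{t}\,Y+C_\ell t^{2\ell+1},
\]
with $C_*$ independent of $\ell$. Now fix $\ell\ge C_*/2$. Then $(t^{-2\ell}Y)'\le C_\ell t$. For each fixed $\kappa$ we have $Y=O(t^{2\ell+2})$ as $t\to0$, so integration gives $Y\le C_\ell t^{2\ell+2}$ uniformly in $\kappa$. Therefore $Y<1$ on an interval $[0,T]$ that does not depend on $\kappa$.

\emph{Step 4. The limit.} By the equation and the choice of $N$, the solutions are bounded in $C^6(\Omega_T)$. A subsequence converges in $C^5(\Omega_T)$ to a strong solution with datum $\phi_0$. The nonnegative functions $h=1\pm\psi$ solve linear equations
\[
\p_th=\theta(\psi)\Delta h+\mathbf b_\pm\cdot\na h+c_\pm h
\]
with bounded coefficients. By the strong maximum principle, $h>0$ for $t>0$ unless $h(0)\equiv0$. This proves Theorem~\ref{thm:wp}(i).\qed

\subsection{Regular potentials}\label{sec:fb}

Let $\phi_0$ be a free boundary datum. Near $\p D$, the function $m(\phi_0)$ is the squared distance to $\p D$ times a smooth positive function. Hence
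\[
\delta=\sqrt{m(\phi_0)},\qquad\N=\frac{\na\phi_0}{\delta},\qquad b=\frac1{\delta+|\N|^2}
\]
are smooth on $\overline D$. On $\p D$ we have $\delta=0$, $\na\delta\ne0$ and $\N\ne0$.

\emph{Step 1. Reduction to a fixed domain.} For a function $\rho$ that is small in $C^1(\overline D)$, define $\psi=\psi[\rho]$ by
\begin{equation}\label{eq:ansatz}
\Xi(x)=x-b\rho\,\N,\qquad\psi\circ\Xi=\phi_0+\delta^2b\rho\quad\text{on }\overline D.
\end{equation}
We extend $\Xi$ to a diffeomorphism of $\Omega$ close to the identity and put $\psi\circ\Xi=\phi_0$ outside $D$. Let
\[
\Lambda\rho=(\rho,\na\rho,\delta\na^2\rho).
\]
The pulled-back gradient is $(\na\Xi)^{-\top}\na$, and its coefficients are smooth functions of $(x,\rho,\na\rho)$. Since $\na(\psi\circ\Xi)=\delta\big(\N+2b\rho\na\delta+\delta\na(b\rho)\big)$, we have
\begin{align*}
m(\psi)\circ\Xi&=\delta^2M(x,\rho),&M(x,0)&=1,\\
(\na\psi)\circ\Xi&=\delta\,\mathbf a(x,\rho,\na\rho),&\mathbf a(x,0,0)&=\N,\\
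(\p_t\psi)\circ\Xi&=\delta\,b(\delta+\N\cdot\mathbf a)\,\p_t\rho,\\
(-\Delta\psi+F'(\psi))\circ\Xi&=\tilde\mu(x,\Lambda\rho).
\end{align*}
The functions $M,\mathbf a,\tilde\mu$ are smooth for $x\in\overline D$ and small values of the other arguments. The factor $b(\delta+\N\cdot\mathbf a)$ equals one at $\rho=0$. Both sides of the pulled-back equation \eqref{eq:CH} contain a factor $\delta$. After dividing by it, the equation takes the form
\begin{equation}\label{eq:N}
\p_t\rho=\mathcal N(\rho):=\alpha(x,\Lambda\rho)\cdot\Lambda\big[\tilde\mu(x,\Lambda\rho)\big],
\end{equation}
with a smooth coefficient array $\alpha$.

To linearize, put $L\rho=-\Delta(\delta\rho)$. At $\rho=0$ we have
\[
\alpha(x,0)\cdot\Lambda h=\delta^{-1}\di(\delta^2\na h)=-Lh-h\Delta\delta.
\]
The first variation of $\psi[\rho]$ at a fixed point of $D$ is $\delta\rho$. So the first variation of $\tilde\mu$ is
\[
L\rho+\big(F''(\phi_0)\delta-b\,\N\cdot\na\mu_0\big)\rho,\qquad\mu_0=-\Delta\phi_0+F'(\phi_0).
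\]
Consequently
\begin{equation}\label{eq:lin}
\mathcal N'(0)\rho=-L^2\rho+\alpha_1(x)\cdot\Lambda\rho\qquad\text{with }\alpha_1\in C^\infty(\overline D).
\end{equation}

\emph{Step 2. Function spaces.} For an integer $k\ge0$ let
\[
X^k=\{\rho:\ \delta^j\rho\in H^{k+j}(D)\text{ for }0\le j\le k+1\}.
\]
By the Leibniz rule and induction on $j$, an equivalent norm is
\[
|\rho|_k=\sum_{a=0}^{2k+1}\big\|\delta^{(a-k)_+}\na^a\rho\big\|_{L^2(D)}.
\]
This form shows that $\Lambda:X^{k+1}\to X^k$ is bounded.

\begin{Lemma}\label{lem:X}
(i) For a suitable scalar product, $L$ is positive and self-adjoint on $X^0$ with compact inverse, and $X^k$ is the domain of $L^k$.

(ii) Let $k\ge d+3$, and let $\Phi(x,h)$ be smooth near $h=0$ with $\Phi(x,0)=0$. Then
\[
|h_1h_2|_k\le C\big(|h_1|_k|h_2|_{k-1}+|h_1|_{k-1}|h_2|_k\big),\qquad|\Phi(\cdot,h)|_k\le C|h|_k\ \text{ if $|h|_{k-1}$ is small}.
\]
\end{Lemma}

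\begin{proof}
(i) We use Hardy's inequality in the following form: if $y\in H^{j+1}\cap H^1_0(D)$, then $y/\delta\in H^j(D)$. In boundary coordinates it follows from $y(x)/x_d=\int_0^1\p_dy(x',sx_d)\,\mathrm ds$. Conversely, $y\in H^1$ and $y/\delta\in L^2$ imply $y\in H_0^1$. Thus $X^0=\{\rho:\delta\rho\in H^1_0\}$, and we use the scalar product $(\rho,h)=\int_D\na(\delta\rho)\cdot\na(\delta h)$.

Given $h\in X^k$, solve $-\Delta y=h$ with $y\in H^{k+2}\cap H_0^1$. Then $\rho=y/\delta\in H^{k+1}$. For $1\le i\le k+1$, the function $\Delta(\delta^iy)$ is a combination, with smooth coefficients, of $\delta^ih$, $\na(\delta^{i-1}y)$ and $\delta^{i-2}y$. By induction on $i$ these lie in $H^{k+i}$, so elliptic regularity gives $\delta^iy\in H^{k+2+i}$. Hence $\rho\in X^{k+1}$, and $L:X^{k+1}\to X^k$ is an isomorphism.

For $\rho,h\in X^1$ we have $(L\rho,h)=\int_D\delta\,L\rho\,Lh$. So $L$ is densely defined, symmetric, positive and onto, and therefore self-adjoint. Its inverse is compact because $H^2\cap H^1_0$ embeds compactly into $H^1_0$.

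(ii) By the product and chain rules it suffices to bound
\[
\delta^{(a_1+\dots+a_l-k)_+}|\na^{a_1}h_1|\cdots|\na^{a_l}h_l|
\]
in $L^2$, where $a_1\ge a_2\ge\dots\ge a_l$ and $\sum a_i\le2k+1$. Let $s=\lfloor d/2\rfloor+1$, so that $k\ge2s+1$. For $i\ge2$ we have $a_i\le k$, and the Sobolev embedding gives
\[
\|\delta^{e_i}\na^{a_i}h_i\|_\infty\le C|h_i|_{k-1},\qquad e_i=(a_i-k+1+s)_+.
\]
It remains to check that $(a_1-k)_++\sum_{i\ge2}e_i\le(\sum_ia_i-k)_+$. This is clear if all $e_i$ vanish. Otherwise $a_1\ge k-s$, so $(a_1-k)_+\le a_1-k+s$, while each positive $e_i$ is at most $a_i-s$.
\end{proof}

\emph{Step 3. Fixed point.} Fix $k\ge d+3$. Differentiating \eqref{eq:N} gives
\[
\mathcal N'(\rho)h=\big(\alpha'(x,\Lambda\rho)\Lambda h\big)\cdot\Lambda[\tilde\mu(x,\Lambda\rho)]+\alpha(x,\Lambda\rho)\cdot\Lambda\big[\tilde\mu'(x,\Lambda\rho)\Lambda h\big].
\]
We apply Lemma~\ref{lem:X}(ii) at the levels $k$ and $k+1$. If $|\rho|_{k+1}$ is small, it yields
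\begin{equation}\label{eq:tame}
\big|(\mathcal N'(\rho)-\mathcal N'(0))h\big|_k\le C\big(|\rho|_{k+2}|h|_{k+1}+|\rho|_{k+1}|h|_{k+2}\big).
\end{equation}
Let $Z=C([0,T];X^{k+1})\cap L^2(0,T;X^{k+2})$. By the spectral theorem, the solution of $\p_t\rho+L^2\rho=h$ satisfies
\[
\|\rho\|_Z\le C\big(|\rho(0)|_{k+1}+\|h\|_{L^2(0,T;X^k)}\big),
\]
with $C$ independent of $T$. By \eqref{eq:lin} and \eqref{eq:tame}, the map $\rho\mapsto\mathcal N(\rho)+L^2\rho$ is Lipschitz from the ball of small radius $R$ in $Z$ to $L^2(0,T;X^k)$, with constant $C(\sqrt T+R)$. Fix $R$ small, and then $T$ and $|\rho(0)|_{k+1}$ small. The contraction principle gives a unique solution of \eqref{eq:N} in this ball, and
\begin{equation}\label{eq:fp}
\|\rho\|_Z\le C\big(|\rho(0)|_{k+1}+\sqrt T\,|\mathcal N(0)|_k\big).
\end{equation}

We have $X^{k+1}\subset H^{k+1}(D)$, and \eqref{eq:N} expresses time derivatives through space derivatives. So $\rho\in C^6(\overline D\times[0,T])$ if $k$ is large, which we assume from now on. The identity $m(\psi)\circ\Xi=\delta^2M$ with $M>0$ gives both conditions on $\Gamma$ and shows that $\{|\psi(t)|<1\}=\Xi(D,t)$. With $\rho(0)=0$ we obtain Theorem~\ref{thm:wp}(ii).\qed

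\begin{proof}[Proof of Corollary~\ref{cor:film}]
Steps 1--3 apply without change with $\delta=\sqrt{\phi_0}$. For weak-strong uniqueness choose $\pi\le-c$ on $\PP$ and $\B=-\G$. The two solutions have the same mass, so Poincar\'e's inequality lets us omit $\frac12w^2$ from $\E$. Accordingly $\sigma=-\Delta w-\lambda$ and $\R=\J-n\na\pi$. Identity \eqref{eq:R} is now needed only for $\jj=\phi\G$, where it follows directly from \eqref{eq:flux}.

Since $m$ is linear, the term $w^2\G$ is absent from $P_1$ and $P_2$. Hence $P_1+P_2\le C\E$ and $P_3=P_4=0$. This gives \eqref{eq:rel} without using Lemma~\ref{lem:basic}, Lemma~\ref{lem:H} or an upper bound for $\phi$.
\end{proof}

\subsection{Global uniqueness near stable equilibria}

Call a function \emph{symmetric} if it is even in each coordinate. This corresponds to Neumann conditions on a box and removes the translation invariance. Let $\phi_*$ be a symmetric free boundary datum. Let $\mathcal A$ be the set of symmetric functions in $H^1(\Omega;[-1,1])$ with the same mass as $\phi_*$. We use the notation of Section~\ref{sec:fb} with $\phi_*$ in place of $\phi_0$.

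\begin{Theorem}\label{thm:global}
Let $F$ be regular, and let $\phi_*$ be a strict local minimizer of $E_{mix}$ in $\mathcal A$ with respect to the $L^2$ distance. If $\rho_0$ is symmetric and small in $X^{k+1}$, and $\psi[\rho_0]\in\mathcal A$, then \eqref{eq:CH} has a strong solution with datum $\psi[\rho_0]$ for all times. It is the only weak solution with this datum, symmetric or not.
\end{Theorem}

\begin{proof}
By minimality the chemical potential of $\phi_*$ is constant on $D$, so $\mathcal N(0)=0$. By \eqref{eq:fp} there are $T$ and $C$ such that, for small $\gamma$, every datum with $|\rho(0)|_{k+1}\le\gamma$ has a solution on $[0,T]$ with $\|\rho\|_Z\le C\gamma$. Symmetry is preserved because the fixed point is unique. At some time $t_1\in[T/2,T]$ this solution lies in
\[
\mathcal K=\big\{|\rho|_{k+1}\le C\gamma,\ |\rho|_{k+2}\le C\gamma\sqrt{2/T}\big\},
\]
which is compact in $X^{k+1}$.

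For small $\rho$, the equality $\psi[\rho]=\phi_*$ implies $\rho=0$. To see this, note that $\arcsin\phi_*$ is smooth on $\overline D$ with gradient $\N$. Applying $\arcsin$ to \eqref{eq:ansatz} gives $-b|\N|^2\rho=b\delta\rho+O(\rho^2)$, that is, $\rho=O(\rho^2)$. By compactness there is $\gamma'>0$ such that
\[
\rho\in\mathcal K,\quad\|\psi[\rho]-\phi_*\|_2\le\gamma'\qquad\Longrightarrow\qquad|\rho|_{k+1}\le\gamma.
\]

The minimum of $E_{mix}$ on $\{\phi\in\mathcal A:\|\phi-\phi_*\|_2=\gamma'\}$ is attained. After decreasing $\gamma'$, it exceeds $E_{mix}(\phi_*)$. Mass is conserved and the energy does not increase, so for small $\rho_0$ the solution never reaches this sphere. Hence $|\rho(t_1)|_{k+1}\le\gamma$, and the construction can be repeated indefinitely with steps of length at least $T/2$. Uniqueness follows from Theorem~\ref{thm:rel}.
\end{proof}

\section{Conclusion}

Including the multiplier of the constraint $|\phi|\le1$ makes the relative energy method applicable where the mobility vanishes. It gives weak-strong uniqueness for the degenerate model \eqref{eq:model} across moving free boundaries. Together with the strong solutions of Section~6, it shows that the weak solution of the degenerate Cahn-Hilliard equation is determined by regular data with pure phases, up to the first singularity.

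Uniqueness for general data of finite energy, and after singularities such as the collision of two free boundaries, remains open. We have constructed strong solutions only for the equations without flow and bulk stress. Moving free boundaries for mobilities that vanish to higher order are not covered.

\section{Appendix}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
We use the existence theorem for positive mobility in \cite[Section~4]{B}. Suppose that $\varepsilon_1>0$, that $n,\tau,\eta$ are continuous with positive upper and lower bounds, that $A\ge0$ is bounded in $C^1(\mathbb R)$, and that $F\in C^2(\mathbb R)$ is bounded below with bounded $F''$. Then there is a solution with the properties in Definition~\ref{def:weak}, apart from $|\phi|\le1$. The last term in \eqref{eq:flux} is then $A(\phi)q\di(n(\phi)\bz)$. The Galerkin proof in \cite{B} is written for a bounded domain in $\mathbb R^3$. It applies equally on a torus with $d\le3$, with or without the flow.

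Write $F=F_0+F_1$ with $F_0''=f$ and $F_1(0)=F_1'(0)=0$. Extend $F_0$ to a function in $C_c^2(\mathbb R)$, extend $A$ by zero, and extend $\tau,\eta$ by constants. Let $T_\kappa$ be the projection onto $[-1+\kappa,1-\kappa]$, and set
\[
n_\kappa=n\circ T_\kappa,\qquad F_{1,\kappa}''=F_1''\circ T_\kappa,\qquad W_\kappa''=n_\kappa^{-2},
\]
where $F_{1,\kappa}$ and $W_\kappa$ vanish at $0$ together with their first derivatives. Consider the solutions for $n_\kappa$, $F_0+F_{1,\kappa}$ and $\varepsilon_1+\kappa$.

The energy inequality gives bounds that are uniform in $\kappa$. We test the equation for $\phi$ with $W_\kappa'(\phi)$ and, by density, the flux identity with $\na\phi/n_\kappa^2(\phi)\in H^1$. The functions $A/n_\kappa$ and $An_\kappa'/n_\kappa^2$ are uniformly bounded, and $F_{1,\kappa}$ is convex. Hence
\[
\ddt\int W_\kappa(\phi)+\|\Delta\phi\|_2^2\le C\|\na\phi\|_2^2+C\|q\|_2\big(\|\Delta\phi\|_2+\|\na\phi\|_4^2\big).
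\]
For $d\le3$ we have $\|\na\phi\|_4^2\le C\|\na\phi\|_2^{1/2}\|\Delta\phi\|_2^{3/2}$, and $W_\kappa$ is uniformly bounded on $[-1,1]$. So $\phi_\kappa$ is bounded in $L^2(0,T;H^2)$ and $W_\kappa(\phi_\kappa)$ is bounded in $L^\infty(0,T;L^1)$. No bound for $\na q$ is needed here.

By the Aubin-Lions lemma, along a subsequence $\phi_\kappa,\na\phi_\kappa,\u_\kappa$ converge a.e. and strongly in $L^2(\Omega_T)$, while $\Delta\phi_\kappa,q_\kappa,\na\u_\kappa,\J_\kappa$ converge weakly. Since $W_\kappa(s)\ge(|s|-1)_+^2/(4\kappa)$, the limit satisfies $|\phi|\le1$.

The coefficients that multiply $\na\phi_\kappa$ in the flux identity and in the equation for $q$ are uniformly bounded and converge a.e. on $\{|\phi|<1\}$. On the complement $\na\phi=0$ a.e. Their products with $\na\phi_\kappa$ therefore converge strongly in $L^2(\Omega_T)$. Also $\kappa\na q_\kappa\to0$ in $L^2(\Omega_T)$. We can thus pass to the limit in all equations, which also give weak continuity in time and the initial values.

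Finally, $F_{1,\kappa}\to F_1$ uniformly on $[-1,1]$ and $F_{1,\kappa}\ge F_{1,\kappa}\circ T_0$. Lower semicontinuity then gives \eqref{eq:energy}.
\end{proof}

\end{document}
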